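\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\TT{\mathbb{T}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\lo}{{\mathrm{lo}}}
\newcommand{\hi}{{\mathrm{hi}}}
\DeclareMathOperator\Real{Re}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\Div{div}

\begin{document}

\title[Non-uniqueness of invariant measures]{Non-uniqueness of invariant measures in the stochastic Navier--Stokes equations}
\author{Claude}
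\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the 2D Navier--Stokes equations on the torus, driven by white noise acting on Fourier modes of a common length, have several ergodic invariant measures when the viscosity is small. The only exception is the case of length one, where the invariant measure is always unique. This confirms an expectation of Hairer and Mattingly for every force of this type. We also show that a single forced mode can produce arbitrarily many ergodic measures, and that stationary solutions are not unique in three dimensions under a random Beltrami force.
\end{abstract}
\maketitle

\section{Introduction}

Random stirring tends to make a viscous fluid forget its initial state. The usual setting in which to make this precise is the vorticity equation on the torus $\TT^2:=(\RR/2\pi\ZZ)^2$,
\begin{equation}\label{SNS}
d\om+u\cdot\nabla\om\,dt=\nu\Delta\om\,dt+\sum_{i=1}^p\sigma_i\,e_i\,dW_i\,,\qquad u=\nabla^\perp\Delta^{-1}\om\,.
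\end{equation}
Here the $W_i$ are independent Brownian motions, the $\sigma_i$ are nonzero constants, and
\[
e_i(x):=\cos(k_i\cdot x+\varphi_i)\,,\qquad k_i\in\ZZ^2\setminus\{0\}\,,
\]
are linearly independent. This equation defines a Markov process on the space of $L^2$ functions of zero mean, and it always has an invariant probability measure~\cite{KS}.

Hairer and Mattingly~\cite{HM} proved that this measure is unique for every $\nu>0$ if the wave vectors $k_i$, each forced with two phases, generate $\ZZ^2$ and do not all have the same length. When either hypothesis fails there is a proper invariant subspace, which carries an invariant measure. For large viscosity there is no other one~\cite{Mattingly}. For small viscosity, they pointed out that the low modes should become unstable and that several invariant measures are to be expected~\cite[Section 2]{HM}.

Transitions of this kind have been established in finite-dimensional models: by Coti Zelati and Hairer for the Lorenz system~\cite{CZH}, and by Bedrossian, Blumenthal, Callis and Liss for the Lorenz 96 system~\cite{BBCL}. For a PDE one must also control the direction of a small perturbation, which lives on a non-compact sphere and can drift to high frequencies. This problem has been studied for linear equations driven by nondegenerate stochastic Navier--Stokes flows~\cite{HPRY,PR}. For a steady sinusoidal force, instability is classical~\cite{MS} and chaotic solutions have recently been found with computer assistance~\cite{Cadiot}. However, we are not aware of any noise for which~\eqref{SNS} has been shown to have two invariant measures.

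In this paper we settle the question when the first-order obstruction is the equality of the lengths, that is, when
\begin{equation}\label{shell}
|k_1|^2=\dots=|k_p|^2=\la\,.
\end{equation}
This includes the Kolmogorov force, where there is only one wave vector. Under~\eqref{shell} the nonlinearity vanishes on $E:=\mathrm{span}\{e_1,\dots,e_p\}$. Hence the dynamics on $E$ is an Ornstein--Uhlenbeck process, which has an ergodic Gaussian invariant measure $\mu_{\mathrm G}$.

To state the result, let us consider the open cone
\[
\cC:=\big\{\om:\ \|\om\|_{L^2}^2<\la\|u\|_{L^2}^2\big\}\,,
\]
which is disjoint from $E$. We call a vector $m\in\ZZ^2\setminus\{0\}$ \emph{low} if $|m|^2<\la$. A subgroup $\Lambda\subset\ZZ^2$ that contains the $k_i$ is \emph{admissible} if it contains a low vector and none of its low vectors is parallel to all the $k_i$. Admissible subgroups exist whenever $\la>1$. If two of the $k_i$ are not parallel, one can take $\Lambda=\ZZ^2$. Otherwise one can take $\Lambda=\ZZ k_1+\ZZ m$, with $m$ a coordinate vector that is not parallel to $k_1$.

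\begin{theorem}\label{T1}
Assume~\eqref{shell}.
\begin{enumerate}
\item If $\la=1$, then $\mu_{\mathrm G}$ is the only invariant measure of~\eqref{SNS} for every $\nu>0$.
\item If $\la>1$, there is $\nu_0>0$ such that, for every $0<\nu<\nu_0$, Equation~\eqref{SNS} has an ergodic invariant measure $\mu$ with $\mu(\cC)=1$. In particular, $\mu\neq\mu_{\mathrm G}$.
\end{enumerate}
More precisely, let $\Lambda$ be admissible and let $\nu<\nu_0(\Lambda)$. For every $\om_0\in\cC$ with Fourier support in $\Lambda$, the averages $\frac1T\int_0^T\mathrm{Law}(\om_t)\,dt$ are tight, and each of their limit points as $T\to\infty$ is an invariant measure that gives full mass to $\cC$.
\end{theorem}

Part (i) is essentially Marchioro's argument~\cite{Marchioro}, and we include it to complete the classification.

\begin{remark}
A typical datum covered by the theorem is $\om_0=a\,e_1+\delta\cos(m\cdot x)$, with $m\in\Lambda$ low, $a$ arbitrarily large and $\delta\ne0$ arbitrarily small. As $\delta\to0$, the solution follows the Ornstein--Uhlenbeck process for longer and longer times. Yet the small term always changes its long-time statistics. Since $\cC$ is open, this persists under small perturbations of the datum with Fourier support in $\Lambda$.
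\end{remark}

Our second result concerns forces with a single frequency. Its three-dimensional part involves the Beltrami fields $B_N:=(\sin Nx_3,\cos Nx_3,0)$.

\begin{theorem}\label{T2}
\begin{enumerate}
\item Suppose that $k_i=\pm(0,N)$ for all $i$, with $N\geq9$. For all small enough $\nu$, Equation~\eqref{SNS} has at least $N^2/4$ ergodic invariant measures.
\item Let $N\geq2$ and $\sigma\neq0$. For all small enough $\nu$, the equations
\[
du+\big((u\cdot\nabla)u+\nabla P\big)\,dt=\nu\Delta u\,dt+\sigma B_N\,dW\,,\qquad \Div u=0\,,
\]
on $\TT^3$ have a stationary solution of zero mean, smooth in space, with $u_3\not\equiv0$ almost surely. It is therefore different from the stationary Gaussian solution, which is a random multiple of $B_N$.
\end{enumerate}
\end{theorem}

Let us describe the ideas behind the proofs. There is a resemblance to the mechanism by which Enciso, Luc\`a and Peralta-Salas~\cite{ELP} produced vortex reconnection. They take a high-frequency eigenfield, which is an exact solution at any amplitude, and add a tiny perturbation of lower frequency. Viscosity damps the perturbation more slowly, so it eventually takes over. After dividing by the size of the perturbation, the problem becomes essentially linear.

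We work on an infinite time interval, with a background that the noise keeps rebuilding. The comparison of decay rates then has to hold for the full nonlinear equation. We obtain it from the quantity $F=\la\|u\|_{L^2}^2-\|\om\|_{L^2}^2$, which measures how much the lower frequencies dominate. Its monotonicity goes back to~\cite{Marchioro} and to the work on Dirichlet quotients of Constantin, Foias, Kukavica and Majda~\cite{CFKM}, and it survives path by path because $F$ does not see the noise. The growth rate of $F$ controls the $H^1$ norm of the rescaled perturbation $\om/\sqrt F$ outside the forced frequency, which provides the missing compactness. It then remains to show that no direction in the cone is stable for the linearized equation. For this we combine Pontryagin's theorem on indefinite inner products with an argument in the spirit of Furstenberg and Kifer~\cite{FK}.

In Section~\ref{S.eigen} we set up the equation for a perturbation of a random eigenfield. Section~\ref{S.euler} contains an instability result for the linearized Euler equations. Theorem~\ref{T1} is proved in three steps in Section~\ref{S.proof}, and Theorem~\ref{T2} in Section~\ref{S.many}. In Section~\ref{S.conclusions} we comment on the proof and on the cases that remain open.

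\section{Low-frequency perturbations of a random eigenfield}\label{S.eigen}

Replacing $\om(t)$ by $\nu^{-1}\om(t/\nu)$, we can assume that the viscosity is $1$ and that the noise is multiplied by
\[
A:=\nu^{-3/2}\,.
\]
We fix a subgroup $\Lambda\subset\ZZ^2$ that contains the $k_i$. Let $H$ be the space of real $L^2$ functions of zero mean with Fourier support in $\Lambda$, which is invariant under~\eqref{SNS}. We write $\|\cdot\|$ for the $L^2$ norm and $u_w:=\nabla^\perp\Delta^{-1}w$. The constants $c,C>0$ depend only on $\Lambda$ and on $k_i,\varphi_i,\sigma_i$.

Let $S\supset E$ be the $\la$-eigenspace of $-\Delta$ in $H$, let $P$ be the orthogonal projection onto $S$, and set $Q:=I-P$. We define
\[
J:=\la(-\Delta)^{-1}-1\,,\qquad F(w,w'):=\langle Jw,w'\rangle\,,\qquad D(w,w'):=\langle(\la+\Delta)Jw,w'\rangle\,,
\]
and write $F(w):=F(w,w)$ and $D(w):=D(w,w)$. The symbols of $F$ and $D$ are $\la/|m|^2-1$ and $(\la-|m|^2)^2/|m|^2$. Therefore $\cC\cap H=\{F>0\}$, $JP=0$, and
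\begin{equation}\label{DH1}
c\|Qw\|_{H^1}^2\leq D(w)\leq C\|Qw\|_{H^1}^2\,.
\end{equation}

For $s\in S$ one has $\Delta^{-1}s=-s/\la$, so
\[
u_s\cdot\nabla s=0\,,\qquad u_s\cdot\nabla w+u_w\cdot\nabla s=-u_s\cdot\nabla Jw\,.
\]
Hence any solution $z_t\in S$ of
\begin{equation}\label{OU}
dz=-\la z\,dt+A\sum_{i=1}^p\sigma_ie_i\,dW_i
\end{equation}
solves the Navier--Stokes equations. For $\rho>0$, so does $\om=z+\rho X$ if and only if
\begin{equation}\label{eqX}
\partial_tX=\Delta X+u_z\cdot\nabla JX-\rho\,u_X\cdot\nabla X\,.
\end{equation}
This equation also makes sense for $\rho=0$.

\begin{lemma}\label{L.cone}
Given $\rho\geq0$, $z\in C([0,T],S)$ and $X_0\in H$, Equation~\eqref{eqX} has a unique solution in $C([0,T],H)\cap L^2([0,T],H^1)$, which depends continuously on $(\rho,z,X_0)$. It satisfies
\begin{equation}\label{dF}
\frac d{dt}F(X)=-2\la F(X)+2D(X)\,.
\end{equation}
In particular, $e^{2\la t}F(X_t)$ is nondecreasing.
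\end{lemma}

\begin{proof}
Since $u_z$ and $u_X$ are divergence-free,
\[
\frac12\frac d{dt}\|X\|^2+\|\nabla X\|^2=\la\langle u_z\cdot\nabla(-\Delta)^{-1}X,X\rangle\leq C|z|\,\|X\|^2\,.
\]
Existence, uniqueness and continuity follow from this bound by the usual two-dimensional energy method. Next we pair~\eqref{eqX} with $JX$. The term $u_z\cdot\nabla JX$ is orthogonal to $JX$, and $u_X\cdot\nabla X$ is orthogonal both to $X$ and to $\Delta^{-1}X$. What remains is $\langle\Delta X,JX\rangle=D(X)-\la F(X)$.
\end{proof}

Since $F(\om)=\rho^2F(X)$, the identity~\eqref{dF} holds for $\om$ along every path, and the cone is forward invariant.

This already proves part (i) of Theorem~\ref{T1}. Indeed, if $\la=1$ and $\Lambda=\ZZ^2$, then $-F(\om)$ is comparable to $\|Q\om\|^2$, and it decays exponentially by~\eqref{dF}. Any invariant measure is then supported on $S$, where $\mu_{\mathrm G}$ is the only invariant measure of~\eqref{OU}.

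\section{An instability result for the linearized Euler equations}\label{S.euler}

From now on $\la>1$ and $\Lambda$ is admissible. Let $\cH$ be the complexification of $QH$, to which we extend $F$ and $D$ as Hermitian forms. We split $\cH=\cH_\lo\oplus\cH_\hi$ according to whether $|m|^2<\la$ or $|m|^2>\la$, and set $n_0:=\dim\cH_\lo<\infty$. Then
\[
F(w)=|w_\lo|_J^2-|w_\hi|_J^2\,,
\]
where the norm $|w|_J:=\langle|J|w,w\rangle^{1/2}$ is equivalent to $\|w\|$ on $\cH$.

For $s\in E$ we consider the operator on $\cH$
\[
L_s:=Q\,u_s\cdot\nabla J=-T_s+K_s\,,\qquad T_s:=Q\,u_s\cdot\nabla\,,\qquad K_s:=\la\,Q\,u_s\cdot\nabla(-\Delta)^{-1}\,.
\]
The operator $K_s$ is compact. The operator $T_s$ is skew-adjoint, and the trigonometric polynomials form a core for it. This is because $Q\,u_s\cdot\nabla\, Q$ differs by a bounded operator of finite rank from the generator $u_s\cdot\nabla$ of a smooth area-preserving flow. Hence $L_s$ generates a group, and its spectrum off the imaginary axis consists of isolated eigenvalues of finite multiplicity. On its domain, which contains $\cH\cap H^1$,
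\begin{equation}\label{skew}
F(L_sw,w')=-F(w,L_sw')\,.
\end{equation}

Given a path $\gamma\in L^2_{\mathrm{loc}}([0,\infty),E)$, we denote by $\Phi_t^\gamma$ the solution operator on $\cH$ of
\begin{equation}\label{lin}
\partial_tw=\Delta w+L_{\gamma(t)}w\,.
\end{equation}
This is the equation for $QX$ when $\rho=0$ and $z=\gamma$. Standard energy estimates show that $\Phi^\gamma_t$ is compact for $t>0$, that $\Phi_t^\gamma w$ is continuous in $\gamma\in L^2([0,t],E)$, and that
\begin{equation}\label{normPhi}
\|\Phi_t^\gamma\|\leq\exp\Big(C\int_0^t|\gamma|\Big)\,.
\end{equation}

We say that a closed subspace $Y\subset\cH$ is \emph{invariant} if $\Phi_t^\gamma Y\subset Y$ for all $t$ and $\gamma$, and \emph{positive} if it contains a vector with $F>0$. Taking $\gamma=0$, one sees that an invariant subspace reduces $\Delta$. In particular, $Y=Y_\lo\oplus Y_\hi$. Taking $\gamma=\pm s/\ep$ on $[0,\ep t]$ gives the operators $e^{t(\ep\Delta\pm L_s)}$. As $\ep\to0$ they converge strongly to $e^{\pm tL_s}$ by the Trotter--Kato theorem, so $Y$ is also invariant under the group generated by $L_s$.

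The goal of this section is to find exponential behavior inside every positive invariant subspace, with uniform bounds:

\begin{theorem}\label{T.unstable}
There are bounded open neighborhoods $\cO_i$ of $e_i$ in $E$ and a compact set $\cK\subset\cH$ of unit vectors with the following property. For every positive invariant subspace $Y$ there is an index $i$ such that, for all $b\in\cO_i$, the operator $L_b$ has an eigenvector $v\in Y\cap\cK$ whose eigenvalue $\zeta$ satisfies
\[
c\leq|\Real\zeta|\leq|\zeta|\leq C\,.
\]
\end{theorem}

We first show that a sinusoidal shear has no neutral modes other than the obvious ones. This is a variant of Rayleigh's classical argument; see~\cite{LX} for related results and for the use of indefinite forms in this problem. Let $Q_i$ be the orthogonal projection of $\cH$ onto the modes that are not parallel to $k_i$. It commutes with $L_{e_i}$, and $L_{e_i}$ vanishes on its kernel.

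\begin{lemma}\label{L.neutral}
The restriction of $L_{e_i}$ to $Q_i\cH$ has no eigenvalues on the imaginary axis.
\end{lemma}

\begin{proof}
Let us write $k:=k_i$, $y:=k\cdot x+\varphi_i$ and $x':=k^\perp\cdot x$. Then $\Delta=\la(\partial_{x'}^2+\partial_y^2)$ and $u_{e_i}\cdot\nabla=\sin y\,\partial_{x'}$. The operator preserves the span of each chain of modes $\{m+nk:n\in\ZZ\}$. So it is enough to consider an eigenvector $w$ supported on one chain, with $m$ not parallel to $k$. Such a function is $e^{i\alpha x'}$ times a function of $y$, with $\alpha\neq0$. We write the eigenvalue as $-i\alpha c_0$ with $c_0\in\RR$.

Suppose first that $c_0=0$. Then $g:=Jw\neq0$, and $\sin y\cdot g$ is an eigenfunction of $-\Delta$ with eigenvalue $\la$ or zero. Hence the coefficients of $g$ along the chain satisfy $|g_{n-1}|=|g_{n+1}|$ whenever $|m+nk|\neq|k|$. Being square summable, they vanish for large $|n|$. Let $n_-\leq n_+$ be the extreme indices with $g_n\neq0$. The points $m+(n_\pm\pm1)k$ must then lie on the circle of radius $|k|$, at a distance of at least $2|k|$ from each other. So they are antipodal and $m$ is parallel to $k$, a contradiction.

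Suppose now that $c_0\neq0$. Since $JP=0$, adding $(-i\alpha c_0)^{-1}P(u_{e_i}\cdot\nabla Jw)$ to $w$ produces an eigenfunction of $u_{e_i}\cdot\nabla J$. We write it as $e^{i\alpha x'}(\phi''-\alpha^2\phi)$, where $\phi\in H^2_{\mathrm{loc}}(\RR)$ is $2\pi$-periodic up to a constant phase. With $U:=\sin y-c_0$, the eigenvalue equation is
\[
U\,(\phi''-\alpha^2\phi)+\sin y\,\phi=0\,.
\]
At a zero of $U$ we have $\sin y\neq0$, so $\phi$ must vanish there because $\phi''$ is locally square integrable. Away from the zeros, $\chi:=\phi/U$ solves $(U^2\chi')'=\alpha^2U^2\chi$. Thus, on any compact interval where $U\ne 0$,
\[
\int U^2\big(|\chi'|^2+\alpha^2|\chi|^2\big)\,dy=\Big[\phi'\bar\phi-\frac{U'}U|\phi|^2\Big]\,.
\]
If $U$ has no zeros, the right hand side vanishes over a period. Otherwise we let the endpoints tend to two consecutive zeros. Near such a zero $y_0$ one has $\phi=O(|y-y_0|)$, since $\phi\in C^1$, and $U'/U=O(|y-y_0|^{-1})$. So the right hand side tends to $0$. In both cases $\phi\equiv0$.
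\end{proof}

We will use Pontryagin's theorem~\cite{Pontryagin} in the following form. Consider a Hilbert space with a nondegenerate bounded Hermitian form, given by a boundedly invertible operator whose positive spectral subspace has dimension $1\leq n<\infty$. Then any operator that is self-adjoint with respect to the form has an $n$-dimensional invariant subspace contained in its domain. In particular, it has an eigenvector.

\begin{proof}[Proof of Theorem~\ref{T.unstable}]
Let us first construct $\cO_i$ and $\cK$. By~\eqref{skew}, the eigenvectors of $L_{e_i}$ with $\Real\zeta>0$ span a subspace on which $F$ vanishes. This subspace meets $\cH_\hi$ trivially, so its dimension is at most $n_0$. The same holds for $\Real\zeta<0$. Hence $L_{e_i}$ has finitely many eigenvalues off the imaginary axis. We surround them by a union $\Gamma$ of small circles bounding closed discs that do not meet the axis.

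Set $r_b:=(\zeta+T_b)^{-1}$ for $\Real\zeta\neq0$. The operators $T_b$ have a common core, on which they depend continuously on $b$. So $r_b$ and $r_b^*$ are strongly continuous in $(\zeta,b)$. As $K_b$ is compact and linear in $b$, the operators $r_bK_b$ and $r_bK_br_b$ are norm continuous. For $\zeta\in\Gamma$ and $b$ close to $e_i$ we then have
\[
(\zeta-L_b)^{-1}=r_b+(I-r_bK_b)^{-1}r_bK_br_b\,.
\]
The first term is holomorphic inside $\Gamma$. Therefore the finite-rank Riesz projection $\Pi_b$ of $L_b$ associated with $\Gamma$ is norm continuous in $b$. We choose a small ball $\cO_i$ such that $\|\Pi_b-\Pi_{e_i}\|<1$ on its closure. We let $\cK$ be the set of unit vectors in the ranges of the $\Pi_b$, with $b\in\overline{\cO_i}$ and $1\leq i\leq p$. This set is compact.

Now let $Y$ be a positive invariant subspace, so that $Y_\lo\neq\{0\}$. As $\Lambda$ is admissible, there is an index $i$ with $Q_iY_\lo\neq\{0\}$. The closure $Y'$ of $Q_iY$ is the sum of its low and high parts, is invariant under $J$, and has a nontrivial low part. It is also invariant under the group $e^{tL_{e_i}}$, which preserves $F$. Hence the generator of this group on $Y'$ is skew-adjoint with respect to $F$. By Pontryagin's theorem it has an eigenvector $v_0\in Y'$, and by Lemma~\ref{L.neutral} its eigenvalue $\zeta_0$ is not imaginary.

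Since $(e^{L_{e_i}}-I)Q_i=e^{L_{e_i}}-I$, this operator maps $Y'$ into $Y$. It follows that
\[
v_0=(e^{\zeta_0}-1)^{-1}(e^{L_{e_i}}-I)v_0\in Y\,.
\]

Finally, take $b\in\cO_i$. The resolvent of $L_b$ preserves $Y$ for large $|\Real\zeta|$, as it is a Laplace transform of the group. By analytic continuation it does so on $\Gamma$ too, so $\Pi_bY\subset Y$. Moreover $\Pi_bv_0\neq0$, because $\Pi_{e_i}v_0=v_0$ and $\|\Pi_b-\Pi_{e_i}\|<1$. Thus $\Pi_bY$ is a nontrivial finite-dimensional subspace of $Y$ that is invariant under $L_b$. It contains a unit eigenvector, whose eigenvalue lies inside $\Gamma$.
\end{proof}

\section{Construction of a second invariant measure}\label{S.proof}

In this section we complete the proof of Theorem~\ref{T1}. We will show that when $A$ is large the linearized equation has growing solutions in every positive invariant subspace (Step~1), that no vector with $F>0$ can be almost surely stable (Step~2), and that this keeps the nonlinear solutions away from $E$ (Step~3).

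We denote by $\PP_a$ the law of the solution of~\eqref{OU} that starts at $a\in E$, and by $\PP$ the law of the stationary solution. The latter can be written as $z=A\hat z$, where $\hat z$ is a nondegenerate stationary Ornstein--Uhlenbeck process on $E$ that does not depend on $A$.

\subsubsection*{Step 1: Growth in positive invariant subspaces}

\begin{proposition}\label{P.growth}
For every $\kappa>0$ there is $A_0$ such that the following holds for $A\geq A_0$. If $Y$ is a positive invariant subspace and $w_1,\dots,w_n$ is a basis of $Y_\lo$, then $\PP$-almost surely
\[
\liminf_{t\to\infty}\frac1t\log\max_j\|\Phi_t^zw_j\|\geq\kappa\,.
\]
\end{proposition}

\begin{proof}
Let us write $w_j(t):=\Phi_t^zw_j$ and introduce the Hermitian matrices
\[
G_{jl}:=F(w_j(t),w_l(t))\,,\qquad \mathbf D_{jl}:=D(w_j(t),w_l(t))\,.
\]
As in Lemma~\ref{L.cone}, $G'=-2\la G+2\mathbf D$. Hence $e^{2\la t}G$ is nondecreasing, $G$ is positive definite for all times, and
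\begin{equation}\label{logdet}
\frac d{dt}\log\det G=-2\la n+2h\,,\qquad h:=\tr(G^{-1}\mathbf D)\geq0\,.
\end{equation}
The function $h$ does not depend on the chosen basis. Since $\det G\leq C\max_j\|w_j(t)\|^{2n}$ and $n\leq n_0$, it suffices to show that almost surely
\begin{equation}\label{goal}
\liminf_{t\to\infty}\frac1t\int_0^th\geq n_0(\kappa+\la)\,.
\end{equation}

Let $i$ be the index that Theorem~\ref{T.unstable} assigns to $Y$. We claim that for every $K>0$ there are $T,\ep>0$, independent of $Y$, such that the following is true for all large $A$. If $I=[t_0,t_0+\tau]$ has length $\tau:=T/A$, and
\begin{equation}\label{good}
b:=\hat z(t_0)\in\cO_i\,,\qquad \sup_{t\in I}|\hat z(t)-b|\leq\ep\,,
\end{equation}
then $\int_Ih\geq K\tau$.

To prove the claim, suppose that $\int_Ih<K\tau$. We change the basis so that $G(t_0)$ is the identity. On $I$, the eigenvalues of $e^{2\la(t-t_0)}G(t)$ are at least $1$, and their product is at most $e^{2K\tau}$ by~\eqref{logdet}. Hence $\frac12\leq G\leq2$ on $I$ if $A$ is large, and by~\eqref{DH1}
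\begin{equation}\label{H1h}
\sum_j\|w_j(t)\|_{H^1}^2\leq Ch(t)\,.
\end{equation}
Let $v\in Y\cap\cK$ be the eigenvector of $L_b$ given by Theorem~\ref{T.unstable}, with eigenvalue $\zeta$. We consider the vector $\xi(t)\in\mathbb C^n$ with components $\xi_j:=F(w_j(t),v)$.

Let us first bound $\xi$ from below. By~\eqref{skew} we have $F(v)=0$, so $|v_\lo|_J=|v_\hi|_J\geq c$. The span of the $w_j(t)$ is an $n$-dimensional subspace of $Y$ on which $F$ is positive definite, so it projects bijectively onto $Y_\lo$. Hence there is $q=\sum_j\beta_jw_j(t)$ with $q_\lo=v_\lo$. As $|q_\hi|_J<|v_\lo|_J$,
\[
|\beta|\,|\xi|\geq\Real F(q,v)\geq|v_\lo|_J\big(|v_\lo|_J-|q_\hi|_J\big)\geq\tfrac12F(q)\geq\tfrac14|\beta|^2\,.
\]
On the other hand, $c\leq\|q\|\leq C|\beta|\sqrt h$ by~\eqref{H1h}. We conclude that
\begin{equation}\label{lower}
|\xi(t)|\geq c\,h(t)^{-1/2}\,.
\end{equation}

Next we follow the evolution of $\xi$. As $\cK$ is compact, there is $M=M(\ep)$ such that the truncation $v_M$ of $v$ to the frequencies $|m|\leq M$ satisfies $\|v-v_M\|\leq\ep$. Setting $\eta_j:=F(w_j,v_M)$, we get $|\eta-\xi|\leq C\ep\sqrt h$. We use now the bounds $|F(\Delta w,v_M)|\leq CM\|w\|_{H^1}$ and $\|L_sw\|\leq C|s|\,\|w\|_{H^1}$, and the identity $F(L_bw,v)=-\bar\zeta F(w,v)$. Together with~\eqref{lin}, \eqref{good} and~\eqref{H1h}, they give
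\[
|\eta'+A\bar\zeta\eta|\leq C(M+A\ep)\sqrt h\,.
\]
Choose $t_1$ in the first third of $I$ and $t_2$ in the last third with $h(t_1),h(t_2)\leq3K$. Integrating the derivative of $|\eta|$ between them, and using $\int_I\sqrt h\leq\tau\sqrt K$, we find
\[
A\,|\Real\zeta|\int_{t_1}^{t_2}|\eta|\leq C\sqrt K+C(M+A\ep)\tau\sqrt K\,.
\]
The mean of $h$ over the middle third of $I$ is at most $3K$. So~\eqref{lower} and Jensen's inequality yield
\[
\int_{t_1}^{t_2}|\eta|\geq\frac{c\tau}{\sqrt K}-C\ep\tau\sqrt K\,.
\]
Combining the last two inequalities and recalling that $A\tau=T$, we arrive at
\[
c\leq CK\Big(\frac1T+\ep+\frac MA\Big)\,.
\]
This is false if $T$ is large, $\ep$ is small and then $A$ is large. The claim is proved.

To conclude, let $p_0:=\min_i\PP(\hat z(0)\in\cO_i)>0$ and take $K:=2n_0(\kappa+\la)/p_0$. As $A\to\infty$ we have $\tau\to0$, so the event~\eqref{good} has probability at least $p_0/2$ for large $A$. The process $\hat z$ is mixing. By the ergodic theorem, almost surely a proportion at least $p_0/2$ of the intervals $[l\tau,(l+1)\tau]$ satisfy~\eqref{good}. Since $h\geq0$, this gives~\eqref{goal}.
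\end{proof}

In what follows we fix $A\geq A_0$, where $A_0$ corresponds to $\kappa=1$.

\subsubsection*{Step 2: The cone contains no stable directions}

For a path $\gamma$, let us define the linear subspace
\[
V(\gamma):=\Big\{w\in\cH:\ \limsup_{t\to\infty}\frac1t\log\|\Phi_t^\gamma w\|\leq0\Big\}\,.
\]
For the paths of~\eqref{OU} one has $\int_l^{l+1}|z|=o(l)$ almost surely. By~\eqref{normPhi}, it is then equivalent to take the limit along the integers.

We will need Ruelle's multiplicative ergodic theorem~\cite{Ruelle}. For a stationary sequence of compact operators on a Hilbert space, with $\log^+$ of the norm integrable, it asserts in particular that the vectors with nonpositive growth exponent almost surely form a closed subspace. Hence $V(z)$ is closed $\PP$-almost surely.

\begin{proposition}\label{P.nostable}
There are no $a\in E$ and $\theta\in\cH$ with $F(\theta)>0$ such that $\PP_a(\theta\in V(z))=1$.
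\end{proposition}

\begin{proof}
Suppose that such a pair exists. For $b\in E$ we consider the subspace
\[
Z(b):=\{w\in\cH:\ \PP_b(w\in V(z))=1\}\,.
\]
For Lebesgue-almost every $b$, the space $V(z)$ is closed $\PP_b$-almost surely. For these $b$ the space $Z(b)$ is closed too, since a convergent sequence involves only countably many null sets.

Fix $t>0$. By the Markov property, $\Phi_t^z\theta\in Z(z_t)$ holds $\PP_a$-almost surely. The law of $z_t$ is equivalent to the Lebesgue measure on $E$. So, for almost every $b$, we have $\Phi_t^\gamma\theta\in Z(b)$ for almost every path $\gamma$ of the Ornstein--Uhlenbeck bridge from $a$ to $b$. The support of this bridge consists of all continuous paths from $a$ to $b$, and these are dense in $L^2([0,t],E)$. As $Z(b)$ is closed and $\Phi_t^\gamma\theta$ is continuous in $\gamma$, we infer that
\[
\Phi_t^\gamma\theta\in Z(b)\qquad\text{for all }\gamma\in L^2([0,t],E)\,.
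\]

Let $Y$ be the closed span of all these vectors, with $t$ ranging over the positive rationals. Then $Y\subset Z(b)$ for almost every $b$. Concatenating paths and using the continuity in $t$, we see that $Y$ is invariant and contains $\theta$, so it is positive. But every vector of $Y$ lies in $V(z)$ with $\PP$-probability one, contradicting Proposition~\ref{P.growth}.
\end{proof}

\subsubsection*{Step 3: Rescaling of the perturbation and end of the proof}

We shall write the elements of the cone as $\om=s+\rho\theta$, with $s:=P\om$ and $\rho:=\sqrt{F(\om)}$, and then add the boundary $\rho=0$. Adding such a boundary is a standard device in the theory of stochastic persistence~\cite{Benaim}. Thus we consider the Polish space
\[
\cX:=\{(s,\rho,\theta)\in S\times[0,\infty)\times QH:\ F(\theta)=1\}\,.
\]
Given a point of $\cX$, we solve~\eqref{OU} with $z_0=s$ and~\eqref{eqX} with $X_0=\theta$, and set
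\[
(s_t,\rho_t,\theta_t):=\Big(z_t+\rho\,PX_t,\ \rho\sqrt{F(X_t)},\ \frac{QX_t}{\sqrt{F(X_t)}}\Big)\,.
\]
This is well defined because $F(X_t)\geq e^{-2\la t}$.

The sets $\{\rho>0\}$ and $\{\rho=0\}$ are invariant. On the first one we obtain the Navier--Stokes process $\om_t=s_t+\rho_t\theta_t$. On the second one we obtain the process~\eqref{OU} together with the normalized solution of the linearized equation. Hence this is a Markov process, and it is Feller by Lemma~\ref{L.cone}. By~\eqref{dF},
\begin{equation}\label{logF}
\frac12\log F(X_t)=\int_0^t\big(D(\theta_{t'})-\la\big)\,dt'\,.
\end{equation}

\begin{lemma}\label{L.inv}
Let $\pi$ be an invariant probability measure on $\cX$ with $\int D(\theta)\,d\pi<\infty$. If $\pi(\rho>0)=1$, then $\int D(\theta)\,d\pi=\la$. If $\pi(\rho=0)=1$, then $\int D(\theta)\,d\pi>\la$.
\end{lemma}

\begin{proof}
In the first case $\log\rho_t$ is a stationary process, so $t^{-1}(\log\rho_t-\log\rho_0)\to0$ in probability. By~\eqref{logF} and the ergodic theorem, this quantity converges in $L^1$ to a random variable with mean $\int D\,d\pi-\la$. So this mean is zero.

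In the second case, suppose that $\int D\,d\pi\leq\la$. Passing to an ergodic component, we can assume that $\pi$ is ergodic. Its first marginal is invariant for~\eqref{OU}, so $s\in E$ almost surely and $QX_t=\Phi_t^z\theta$. Therefore
\[
\|\Phi_t^z\theta\|^2=F(X_t)\,\|\theta_t\|^2\,.
\]
By~\eqref{logF} and the ergodic theorem, $\lim t^{-1}\log F(X_t)\leq0$ almost surely. The variables $\|\theta_l\|^2$, $l\in\mathbb N$, are identically distributed and integrable by~\eqref{DH1}, so $\|\theta_l\|^2=o(l)$ almost surely. Hence $\PP_s(\theta\in V(z))=1$ for $\pi$-almost every $(s,0,\theta)$, which contradicts Proposition~\ref{P.nostable}.
\end{proof}

Now take $\om_0\in\cC\cap H$, and let $\pi_T$ be the average over $t\in[0,T]$ of the laws of $(s_t,\rho_t,\theta_t)$. It\^o's formula for the enstrophy gives $\EE\|\om_t\|^2\leq\|\om_0\|^2+CA^2$. Thus $\EE|s_t|^2$ and $\EE\rho_t^2$ are bounded uniformly in time. By~\eqref{logF} and Jensen's inequality,
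\begin{equation}\label{tight}
\int D(\theta)\,d\pi_T=\la+\frac1{2T}\,\EE\log\frac{\rho_T^2}{\rho_0^2}\leq\la+\frac1{2T}\log\frac{\EE\rho_T^2}{\rho_0^2}\leq\la+o(1)\,.
\end{equation}
In view of~\eqref{DH1}, the family $\{\pi_T\}_{T\geq1}$ is tight.

Let $\pi$ be any limit point as $T\to\infty$. It is invariant by the Krylov--Bogoliubov argument, and $\int D\,d\pi\leq\la$ by~\eqref{tight} and the lower semicontinuity of $D$. The restrictions of $\pi$ to $\{\rho>0\}$ and $\{\rho=0\}$ are invariant as well. If the second one were nonzero, Lemma~\ref{L.inv} would give $\int D\,d\pi>\la$. Therefore $\pi(\rho>0)=1$.

The averaged laws of $\om_t$ are the images of $\pi_T$ under the continuous map $(s,\rho,\theta)\mapsto s+\rho\theta$. So they are tight, and each of their limit points is the image of some $\pi$ as above. It is then an invariant measure of~\eqref{SNS} that gives full mass to $\cC\cap H$, and so do almost all its ergodic components. This proves Theorem~\ref{T1}, with $\nu_0:=A_0^{-2/3}$.

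\section{Kolmogorov and Beltrami forces}\label{S.many}

In this section we deduce Theorem~\ref{T2}. For part (i), let us consider the subgroups
\[
\Lambda_{j,l}:=\ZZ(j,l)+\ZZ(0,N)\,,\qquad \frac N2\leq j<\frac{\sqrt3N}2\,,\qquad-\frac N2<l\leq\frac N2\,,
\]
with $j,l$ integers. There are at least $N\big(\frac{\sqrt3-1}2N-1\big)\geq N^2/4$ of them when $N\geq9$.

The vector $(j,l)$ is low. Since $2j\geq N$, every low vector of $\Lambda_{j,l}$ is of the form $\pm(j,l')$ with $l'\equiv l$ modulo $N$. Hence these subgroups are admissible, and no two of them share a low vector.

For small $\nu$, Theorem~\ref{T1} provides an ergodic invariant measure $\mu_{j,l}$ concentrated on the elements of $\cC$ with Fourier support in $\Lambda_{j,l}$. Every element of $\cC$ has a nonzero Fourier coefficient at some low vector. So the measures $\mu_{j,l}$ are mutually singular, and part (i) follows.

For part (ii) we look for solutions that do not depend on $x_2$. The field $(u_1,u_3)$ then solves the two-dimensional equations in the variables $(x_1,x_3)$. Its vorticity $\om$ satisfies~\eqref{SNS} with $p=1$ and $e_1=\cos Nx_3$. The remaining component solves the linear equation
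\[
du_2+(u_1\partial_1+u_3\partial_3)u_2\,dt=\nu\Delta u_2\,dt+\sigma\cos Nx_3\,dW\,.
\]
We take the admissible subgroup $\Lambda=\ZZ\times N\ZZ$ and the initial data $\om_0=\cos x_1$, $u_2=0$.

The pair $(\om,u_2)$ is a Feller process on pairs of $L^2$ functions of zero mean. It\^o's formula for $\|\om\|^2$ and $\|u_2\|^2$ shows that the time averages of $\EE\|\om\|_{H^1}^2$ and $\EE\|u_2\|_{H^1}^2$ are bounded. Hence the averaged laws have a limit point, which is an invariant measure. The associated stationary solution is smooth in space by parabolic regularity.

If $\nu$ is small, Theorem~\ref{T1} ensures that $\om\in\cC$ almost surely. The low vectors of $\Lambda$ are of the form $(j,0)$ with $j\neq0$, so $\om$ depends on $x_1$ and $u_3\not\equiv0$. Theorem~\ref{T2} is proved.

\section{Conclusions}\label{S.conclusions}

Let us finish with some comments on the role of the different ingredients and on the scope of the result.

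As in~\cite{ELP}, the outcome is decided by a linear problem. The only nonlinear information that we use, apart from well-posedness and the enstrophy bound, is the identity~\eqref{dF}. Large excursions of the solution need not be analyzed, because they cannot take it out of the cone. The linear analysis gives slightly more than we needed. Taking $Y=\cH$ in Proposition~\ref{P.growth} shows that the top Lyapunov exponent of $\mu_{\mathrm G}$, in the original time variable, is larger than any given multiple of $\nu$ when $\nu$ is small.

The admissibility of $\Lambda$ cannot be dropped from the last assertion of Theorem~\ref{T1}. If the force has wave vector $(0,2)$, the datum $\om_0=\cos x_2$ lies in $\cC$, but the solution remains a shear flow and its law converges to $\mu_{\mathrm G}$. When there are two independent wave vectors, a low mode can still be neutral for one frozen background. Step~2 shows that the noise prevents a perturbation from remaining in such a direction.

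Finally, we have not answered the question of Hairer and Mattingly in all cases. The hypotheses of their theorem also fail when the $k_i$ have different lengths but generate a proper subgroup of $\ZZ^2$, for instance when they are collinear. The noise then enters the evolution of $F$, the cone is no longer invariant, and our argument does not apply. Under~\eqref{shell}, the proof gives neither an explicit value of $\nu_0$ nor the exact number of ergodic measures.

\end{document}
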